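\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Stable annuli and non-graphical isoperimetric surfaces]{On stable annuli and non-graphical isoperimetric surfaces in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable CMC hypersurfaces with free boundary in a Euclidean ball are totally geodesic disks or spherical caps. We show that their two basic features, being a disk and being a graph, are lost in general convex bodies, already in $\R^3$. First, we construct a smooth strictly convex body in $\R^3$ containing an embedded, strictly stable CMC annulus with free boundary. The annulus is a strict local minimizer of area under the volume constraint, and the construction works in every higher dimension. Second, we prove that in a generic convex body of $\R^3$ no isoperimetric surface, for any volume, is a graph in any direction. For volume fractions bounded away from $0$ and $1$ this holds on an open and dense set of bodies, which contains smooth strictly convex bodies arbitrarily close to the ball. This disproves the Lipschitz graph conjecture of D. Jerison in dimension three.
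\end{abstract}

\maketitle

\section{Introduction}

Let $B\subset\R^{n+1}$ be a convex body, that is, a compact convex set with interior points. A set $E\subset B$ is an \emph{isoperimetric region} if its perimeter $\Per_B(E)$ in $\inte B$ is least among subsets of $B$ with volume $|E|$. When $\partial B$ is smooth, the regular critical points of this problem are bounded by constant mean curvature (CMC) hypersurfaces $\Sigma$ with \emph{free boundary}, meaning that $\Sigma$ meets $\partial B$ orthogonally along $\partial\Sigma$. Write $N$ for the unit normal of $\Sigma$, and $A_\Sigma$, $\Pi$ for the second fundamental forms of $\Sigma$ and $\partial B$. Then $\Sigma$ is \emph{stable} if
\[
I(f,f)=\int_\Sigma\big(|\nabla f|^2-|A_\Sigma|^2f^2\big)-\int_{\partial\Sigma}\Pi(N,N)f^2\ \geq 0
\]
for all $f\in H^1(\Sigma)$ with $\int_\Sigma f=0$. It is \emph{strictly stable} if the inequality is strict for $f\neq0$. We call a smooth body \emph{strictly convex} if $\Pi>0$.

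In a ball, the stable hypersurfaces are the totally geodesic disks and the spherical caps. For $n=2$ this follows from the work of Ros and Vergasta \cite{RV}, completed by Nunes \cite{N} and by Barbosa \cite{B}. Wang and Xia \cite{WX} proved it for all $n$. It remains to understand how much of this simplicity is due to convexity alone. In a strictly convex body a stable hypersurface is connected \cite{SZ}, and in $\R^3$ its topology is restricted as follows.

\begin{theorem}[Ros--Vergasta \cite{RV}, Ros \cite{R2}]
Let $\Sigma$ be a compact orientable stable CMC surface with free boundary in a smooth strictly convex body of $\R^3$. Then $\Sigma$ has genus zero and at most three boundary components, or genus one and at most two.
\end{theorem}

Under a pinching condition on $\Pi$, Nunes \cite{N} reduced this list to the disk and the annulus. These results leave open whether a stable surface in a strictly convex body must be a disk, and we know of no earlier example of another type. Our first theorem answers this question in the negative.

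\begin{theorem}\label{annulus}
For every $n\geq2$ there are a smooth strictly convex body $B\subset\R^{n+1}$ and an embedded, strictly stable CMC hypersurface $\Sigma\subset B$ with free boundary which is diffeomorphic to $\Sp^{n-1}\times[0,1]$. Moreover, $\Sigma$ bounds a strict local minimizer $E$ of perimeter: there are $c,\delta>0$ such that
\[
\Per_B(E')\geq\Per_B(E)+c\,|E\triangle E'|^2
\]
for all $E'\subset B$ with $|E'|=|E|$ and $|E\triangle E'|\leq\delta$.
\end{theorem}

For global minimizers, more than trivial topology has been expected. Jerison \cite[Conjecture 2.3]{J} conjectured that, in every bounded convex domain and for every volume, the boundary of an isoperimetric region is a Lipschitz graph. Our second theorem shows that in $\R^3$ the opposite behavior is typical.

Let $\mathcal K$ be the space of convex bodies of $\R^3$ with the Hausdorff distance. For an isoperimetric region $E$ of $B\in\mathcal K$, the \emph{isoperimetric surface} $\Sigma=\partial E\cap\inte B$ is smooth and embedded. We say that $\Sigma$ is a \emph{graph} if its orthogonal projection to some plane is injective.

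\begin{theorem}\label{generic}
For each $\tau\in(0,1/2]$ there is an open and dense set $\mathcal U_\tau\subset\mathcal K$ with the following property. If $B\in\mathcal U_\tau$ and $E$ is an isoperimetric region of $B$ with $\tau\leq|E|/|B|\leq1-\tau$, then the Gauss image of $\Sigma=\partial E\cap\inte B$ lies in no closed hemisphere, and $\Sigma$ is not a graph.
\end{theorem}

\begin{corollary}\label{cor}
\textup{(i)} The bodies in which no isoperimetric surface, for any volume, is a graph contain a dense $G_\delta$ subset of $\mathcal K$.

\textup{(ii)} For each $\tau\in(0,1/2]$, every convex body of $\R^3$, in particular the ball, is a Hausdorff limit of smooth strictly convex bodies in which no isoperimetric surface with volume fraction in $[\tau,1-\tau]$ is a graph.
\end{corollary}

We do not decide whether \emph{isoperimetric} surfaces in convex bodies of $\R^3$ are disks (see \cite{R1} for this problem). Theorems \ref{annulus} and \ref{generic} show that this cannot be proved from local minimality alone, nor by showing that they are graphs.

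The proof of Theorem \ref{annulus} starts from a cylinder joining two parallel planes, whose stability was studied by Athanassenas \cite{A} and Vogel \cite{V}. Its horizontal translations are neutral directions for $I$, and strict convexity appears to work against them. Indeed, the stability lemma of \cite{N,B} rests on the identity
\[
\sum_{i=1}^{n+1}I(N_i,N_i)=-\int_{\partial\Sigma}\Pi(N,N)<0
\]
for the coordinates $N_i$ of $N$. We replace the cylinder by a piece of unduloid that runs from just before a neck to a point beyond the next inflection. The negative sign is then carried entirely by the axial translation, which the volume constraint excludes, and the horizontal translations become positive directions.

The proof of Theorem \ref{generic} uses edges. Where an isoperimetric surface crosses an edge of a polytope, its normal must point along the edge, however close to $\pi$ the dihedral angle is. An arbitrarily slight crease in a facet therefore turns the normal by a definite angle at very small scales. Repeating this with ever slighter creases, we turn the normal through a full circle. Free boundary regularity at edges is studied in general by Edelen and Li \cite{EL}; we prove directly the fact that we need.

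\section{A Stability Lemma for Rotational Hypersurfaces}

Put $k=n-1$. Let $\gamma=(r,z):[a,b]\to(0,\infty)\times\R$ be a curve with $\gamma'=(\sin\varphi,\cos\varphi)$ and $|\varphi|<\pi/2$. It generates the embedded hypersurface
\[
\Sigma=\{(r(s)\omega,z(s)):\ s\in[a,b],\ \omega\in\Sp^{k}\}\subset\R^n\times\R,
\]
with unit normal $N=(\omega\cos\varphi,-\sin\varphi)$. The eigenvalues of $dN$ are $-\varphi'$ and, with multiplicity $k$, $\cos\varphi/r$. Hence
\[
|A_\Sigma|^2=(\varphi')^2+k\,r^{-2}\cos^2\varphi .
\]
Write $w=\cos\varphi>0$. If $\Sigma$ has constant mean curvature, then $\Delta N+|A_\Sigma|^2N=0$, and the horizontal components of this equation give
\begin{equation}\label{jacobi}
r^{-k}(r^kw')'+\big(|A_\Sigma|^2-k\,r^{-2}\big)w=0 .
\end{equation}
The next lemma uses the classical separation of variables for liquid bridges (compare \cite{V2}).

\begin{lemma}[Stability Lemma]\label{stab}
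Suppose that $\Sigma$ is a CMC hypersurface with free boundary in $B$ and that $\Pi(N,N)$ equals a constant $q$ on $\partial\Sigma$. Set
\[
\beta_a=r^kw^2(\varphi'\tan\varphi-q)\big|_{s=a},\qquad
\beta_b=r^kw^2(-\varphi'\tan\varphi-q)\big|_{s=b},
\]
and define, on $H^1(a,b)$,
\begin{align*}
J_0(u)&=\int_a^b\big((u')^2-|A_\Sigma|^2u^2\big)r^k\,ds-q\big(r(a)^ku(a)^2+r(b)^ku(b)^2\big),\\
J_1(v)&=\int_a^b(v')^2w^2r^k\,ds+\beta_av(a)^2+\beta_bv(b)^2 .
\end{align*}
If $J_0(u)>0$ for all $u\neq0$ with $\int_a^bu\,r^kds=0$, and $J_1(v)>0$ for all $v\neq0$, then $\Sigma$ is strictly stable.
\end{lemma}

\begin{proof}
Let $f\in H^1(\Sigma)$ have zero mean. Write $f=u(s)+h(s,\omega)$, where $h$ has zero mean on each sphere $\{s\}\times\Sp^k$. Then $\int_a^bu\,r^kds=0$ and
\[
I(f,f)=|\Sp^k|\,J_0(u)+I(h,h).
\]
The first nonzero eigenvalue of $\Sp^k$ is $k$, so
\[
I(h,h)\geq\int_{\Sp^k}\Big(J_0(h(\cdot,\omega))+k\int_a^bh^2r^{k-2}\,ds\Big)d\omega .
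\]
Substitute $h=vw$. By \eqref{jacobi} and an integration by parts,
\[
\int_a^b\Big(((vw)')^2+\big(k\,r^{-2}-|A_\Sigma|^2\big)v^2w^2\Big)r^k\,ds
=\int_a^b(v')^2w^2r^k\,ds+\big[r^kww'v^2\big]_a^b .
\]
Since $ww'=-w^2\varphi'\tan\varphi$, we obtain
\[
I(f,f)\geq|\Sp^k|\,J_0(u)+\int_{\Sp^k}J_1\big(h(\cdot,\omega)/w\big)\,d\omega .
\]
The right side is positive unless $u=0$ and $h=0$.
\end{proof}

\section{Proof of Theorem \ref{annulus}}

Throughout this section $\eps>0$ is small, and all constants depend only on $n$.

\subsection*{The hypersurface}
Let $\lambda=\sqrt k$ and
\[
a=-\frac{\pi}{12\lambda},\qquad b=\frac{3\pi}{4\lambda},\qquad \ell=b-a=\frac{5\pi}{6\lambda}.
\]
On $[a,b]$, solve
\[
r'=\sin\varphi,\qquad z'=\cos\varphi,\qquad \varphi'=k\Big(\frac{\cos\varphi}{r}-1\Big),
\]
with $r(0)=1-\eps$ and $z(0)=\varphi(0)=0$. The resulting hypersurface $\Sigma$ has $\operatorname{tr}dN=k$, so it is CMC. For $\eps=0$ the solution is $r\equiv1$, $\varphi\equiv0$. Differentiating the system with respect to $\eps$ gives, uniformly on $[a,b]$,
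\begin{equation}\label{expansion}
r=1+O(\eps),\quad \varphi=\eps\lambda\sin\lambda s+O(\eps^2),\quad \varphi'=\eps\lambda^2\cos\lambda s+O(\eps^2).
\end{equation}

\subsection*{The body}
We work in the whole $(r,z)$-plane. Put
\[
p_1=\gamma(a),\quad \nu_1=-\gamma'(a),\qquad p_2=\gamma(b),\quad \nu_2=\gamma'(b).
\]
Let $p_3,\nu_3,p_4,\nu_4$ be the mirror images of $p_1,\nu_1,p_2,\nu_2$ under $r\mapsto-r$, and define
\[
f_j(p)=\langle p-p_j,\nu_j\rangle+\eps^3|p-p_j|^2,\qquad j=1,\dots,4 .
\]
The set $\{f_j=0\}$ is a circle of curvature $2\eps^3$ through $p_j$, with outer normal $\nu_j$ at that point.

The angle $\varphi$ is $O(\eps)$, so
\begin{equation}\label{f12}
f_1(\gamma(s))\leq-\tfrac12(s-a),\qquad f_2(\gamma(s))\leq-\tfrac12(b-s).
\end{equation}
Because $\sin\lambda a<0<\sin\lambda b$, the $r$-components of $\nu_1$ and $\nu_2$ are at least $c_0\eps$ for some $c_0>0$, by \eqref{expansion}. Hence, for $j=1,2$,
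\begin{equation}\label{f34}
f_{j+2}(\gamma(s))\leq\langle\gamma(s)-p_j,\nu_j\rangle-2c_0\eps\,r(s)+O(\eps^3)<-\eps^2 .
\end{equation}

Choose a smooth convex function $\chi$ on $\R$ with $\chi=0$ on $(-\infty,-\eps^2]$, $\chi'>0$ on $(-\eps^2,\infty)$ and $\chi(0)=1$. Set
\[
\Phi=\sum_{j=1}^4\chi\circ f_j,\qquad B=\{(x,z)\in\R^n\times\R:\ \Phi(|x|,z)\leq1\}.
\]
The function $\Phi$ is smooth, convex and even in $r$. Therefore $\Phi(|x|,z)$ is smooth and convex. The set $B$ is compact, since $\Phi\leq1$ forces $f_1\leq0$.

By \eqref{f12} and \eqref{f34}, at each point of $\gamma$ at most one of the $f_j$ is $\geq-\eps^2$. It follows that $\Phi(\gamma(s))<1$ for $a<s<b$, and that $\Phi=\chi\circ f_j$ near $p_j$ for $j=1,2$. In particular $1$ is not the minimum of $\Phi$, so it is a regular value and $\partial B$ is smooth.

On $\{\Phi=1\}$ we have
\[
D^2\Phi\geq2\eps^3\sum_j\chi'(f_j)\,\mathrm{Id}>0 .
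\]
The remaining eigenvalues of the Hessian of $\Phi(|x|,z)$ are equal to
\[
\frac{\Phi_r}{r}=\int_0^1\Phi_{rr}(tr,z)\,dt,
\]
which is also positive there. Thus $B$ is strictly convex.

The interior of $\Sigma$ lies in $\inte B$. Near $p_1$ and $p_2$ the meridian of $\partial B$ is the circle $\{f_j=0\}$, which is orthogonal to $\gamma$. So $\Sigma$ has free boundary in $B$. Along $\partial\Sigma$ the vector $N$ is tangent to that meridian, and therefore
\[
\Pi(N,N)=q=2\eps^3 .
\]

\subsection*{Stability}
We check the two hypotheses of Lemma \ref{stab}. Norms are taken in $L^2(a,b)$ unless indicated otherwise.

Let $u\neq0$ satisfy $\int_a^bu\,r^kds=0$. Then $u$ is not constant. Since $r^k=1+O(\eps)$, the unweighted mean of $u$ is $O(\eps)\|u'\|$. Consequently $\|u\|_\infty\leq C\|u'\|$, and by the Poincar\'e inequality on an interval,
\[
\|u\|^2\leq\Big(\frac{\ell^2}{\pi^2}+O(\eps)\Big)\|u'\|^2 .
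\]
As $|A_\Sigma|^2=k+O(\eps)$ and $k\ell^2/\pi^2=25/36$, we get
\[
J_0(u)\geq\Big(\frac{11}{36}-O(\eps)\Big)\|u'\|^2>0 .
\]

Next, \eqref{expansion} gives $\varphi'\tan\varphi=\frac12\eps^2\lambda^3\sin2\lambda s+O(\eps^3)$. Since $\sin2\lambda a=-\frac12$ and $\sin2\lambda b=-1$,
\[
\beta_a=-\tfrac14\eps^2\lambda^3+O(\eps^3),\qquad \beta_b=\tfrac12\eps^2\lambda^3+O(\eps^3).
\]
Every $v\in H^1(a,b)$ satisfies
\[
v(a)^2\leq\tfrac32v(b)^2+3\big(v(b)-v(a)\big)^2\leq\tfrac32v(b)^2+3\ell\|v'\|^2 .
\]
Hence
\[
J_1(v)\geq\big(1-O(\eps)\big)\|v'\|^2+\Big(\tfrac18\eps^2\lambda^3-O(\eps^3)\Big)v(b)^2,
\]
which is positive for $v\neq0$. By Lemma \ref{stab}, $\Sigma$ is strictly stable.

Finally, $\Sigma$ divides $B$ into two regions; let $E$ be one of them. Julin and Pisante \cite[Theorem 1.1, with $\gamma=0$]{JP} proved that, in a bounded $C^{4,\alpha}$ domain, a region bounded by a strictly stable embedded CMC hypersurface with free boundary satisfies the inequality in Theorem \ref{annulus}. This completes the proof. \qed

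\section{Isoperimetric Surfaces in Polytopes}

From now on we work in $\R^3$ and fix $\tau\in(0,1/2]$. Let $\M(B)$ be the family of isoperimetric regions of $B$ with $\tau\leq|E|/|B|\leq1-\tau$. For $E\in\M(B)$ we write $\Sigma=\partial E\cap\inte B$, and $N$ is the unit normal pointing out of $E$. The open ball of radius $\rho$ about $x$ is $U_\rho(x)$.

A point of $B$ is \emph{wet} if it has a neighborhood in $B$ contained in $E$, and \emph{dry} if it has one disjoint from $E$, in both cases up to a null set. The wet points and the dry points form disjoint open subsets of $B$. The remaining points form $\overline\Sigma$.

We use the following known facts. For (F1)--(F3) see Ritor\'e and Vernadakis \cite[Sections 3--5]{RiV}, and for (F4) see \cite[Chapters 21, 26 and 28]{M}.

\begin{itemize}
\item[(F1)] If $B_j\to B$ in $\mathcal K$ and $E_j\in\M(B_j)$, then a subsequence of $E_j$ converges in $L^1$ to some $E\in\M(B)$.

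\item[(F2)] The isoperimetric profile $v\mapsto\min_{|E|=v}\Per_B(E)$ is strictly concave on $[0,|B|]$. Consequently each $E\in\M(B)$ is a \emph{$\Lambda$-minimizer}:
\[
\Per_B(E)\leq\Per_B(E')+\Lambda|E\triangle E'|\quad\text{for all }E'\subset B .
\]
One can take $\Lambda=\Per_B(E)/(\tau|B|)$, which is bounded locally uniformly in $B$.

\item[(F3)] There are $c,\rho_0>0$, locally uniform in $B$, such that for $E\in\M(B)$, $x\in\overline\Sigma$ and $\rho\leq\rho_0$, both $E$ and $B\setminus E$ have volume at least $c\rho^3$ in $U_\rho(x)$.

\item[(F4)] A $\Lambda$-minimizer in an open subset of $\R^3$ has $C^1$ boundary. If $\Lambda$-minimizers with a common $\Lambda$ converge in $L^1_{\rm loc}$, their boundaries converge locally in $C^1$.
\end{itemize}

Suppose that $B_j\to B$ and that $E_j\in\M(B_j)$ converge to $E\in\M(B)$. Then (F3) and (F4) give, respectively:

\begin{itemize}
\item[(C1)] If $x$ is wet for $E$, there is $\rho>0$ such that all points of $B_j\cap U_\rho(x)$ are wet for $E_j$ when $j$ is large. The same holds for dry points.
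\item[(C2)] Every vector in $N(\Sigma)$ is a limit of vectors in $N(\Sigma_j)$.
\end{itemize}
Since (F3) is scale invariant, (C1) also holds for blow-up sequences.

Now let $P$ be a convex polytope and $E\in\M(P)$. A \emph{contact point} is a point of $\overline\Sigma$ in the relative interior of a facet. Near such a point, the union of $E$ with its mirror image in the facet is a $\Lambda$-minimizer in a ball. By (F4) its boundary is $C^1$, and by symmetry its normal along the facet is parallel to the facet. Thus $\overline\Sigma$ is a $C^1$ surface with boundary near each contact point, it meets the facet orthogonally, and $N$ extends continuously to the contact points.

\begin{lemma}[Edge Lemma]\label{edge}
Let $p\in\overline\Sigma$ lie in the relative interior of an edge of $P$, and let $W$ be the wedge such that $P=p+W$ near $p$. There are a unit vector $t$ parallel to the edge and a sequence $\rho_i\to0$ such that:
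\begin{itemize}
\item[(a)] for each $x\in W$ and all large $i$, the point $p+\rho_ix$ is wet if $\langle x,t\rangle<0$ and dry if $\langle x,t\rangle>0$;
\item[(b)] each of the two facets through $p$ contains a sequence of contact points along which $N\to t$.
\end{itemize}
\end{lemma}

\begin{proof}
By (F2) and the usual compactness argument, there is a sequence $\rho_i\to0$ such that $(E-p)/\rho_i$ converges in $L^1_{\rm loc}$ to a set $E_\infty$ that locally minimizes perimeter relative to $\inte W$. By (F3), neither $E_\infty$ nor $W\setminus E_\infty$ is null.

The vector fields $\psi(|x-p|)(x-p)$ are tangent to the edge and to both facets. Hence the monotonicity formula holds at $p$, with the same proof as at an interior point. It shows that the scale invariant integral
\[
\int_{\Sigma\cap U_\rho(p)}\frac{\langle x-p,N\rangle^2}{|x-p|^{4}}
\]
is finite for small $\rho$, and so tends to zero with $\rho$. Therefore $E_\infty$ is a cone.

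By (F4) and reflection, the relative boundary of $E_\infty$ is, away from the edge, a smooth minimal cone orthogonal to the faces of $W$. Consider its trace on the lune $W\cap\Sp^2$ with the two poles removed. The lune has angle $\theta<\pi$, so it contains no great circle. The trace is thus a nonempty disjoint union of arcs of great circles, and each end of an arc either is a pole or meets a side of the lune orthogonally.

An arc ending at a pole is a meridian. Any other arc has its two ends on different sides, since a side without the poles contains no antipodal pair. Such an arc is orthogonal to both faces, so it is the equatorial arc. The equatorial arc crosses every meridian. Hence the trace is either the equatorial arc alone or a union of meridians, finite in number because the perimeter is locally finite.

We exclude the second case. There, the boundary of $E_\infty$ consists of half-planes bounded by the edge. Since $\theta<\pi$, one of them makes an angle $\alpha<\pi/2$ with a face of $W$, with no other half-plane in between. In a cross-section of $W$, let $T$ be the right triangle whose vertices are the origin, the point of this half-plane at distance $1$ from the origin, and the projection of that point to the face. Exchange $E_\infty$ and its complement inside the prism $T\times[-L,L]$. The relative perimeter changes by
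\[
-2L+2L\sin\alpha+\sin\alpha\cos\alpha,
\]
which is negative for large $L$. This contradicts minimality.

Thus $E_\infty=W\cap\{\langle x,t\rangle<0\}$ for one of the two unit vectors $t$ along the edge. Now (a) follows from (C1). Statement (b) follows from (F4), applied to the rescaled sets after reflection in each face.
\end{proof}

A unit vector parallel to a facet $F$ will be called \emph{generic for $F$} if it is neither perpendicular to an edge of $F$ nor parallel to a line through two vertices of $F$. This excludes finitely many vectors.

\begin{lemma}\label{contact}
Every $E\in\M(P)$ has a contact point. If a facet $F$ contains a contact point and $t$ is generic for $F$, then $F$ contains a contact point at which $\langle N,t\rangle\neq0$.
\end{lemma}

\begin{proof}
Suppose there is no contact point. By Lemma \ref{edge}(b), $\overline\Sigma$ meets $\partial P$ at most in vertices. The rest of $\partial P$ is connected, so it is entirely wet or entirely dry. Passing to the complement of $E$ if necessary, assume it is dry, and put $v=|E|$. Then $\Per_P(E)$ is the full perimeter of $E$ in $\R^3$, so
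\[
\Per_P(E)\geq(36\pi)^{1/3}v^{2/3}.
\]
On the other hand, take $x\in\partial P$ and $\rho$ with $|P\cap U_\rho(x)|=v$. Convexity gives $v\leq\frac{2\pi}{3}\rho^3$. It also shows that $P\cap\overline{U_\rho(x)}$ contains the cone from $x$ over $P\cap\partial U_\rho(x)$. Therefore
\[
\Per_P(P\cap U_\rho(x))\leq3v/\rho\leq(18\pi)^{1/3}v^{2/3},
\]
a contradiction.

The contact points in $F$ form a $C^1$ curve with normal $N$, which is closed in the relative interior of $F$. If $\langle N,t\rangle=0$ all along this curve, then $\overline\Sigma$ contains a full chord of $F$ parallel to $t$. As $t$ is generic, one end of the chord lies in the relative interior of an edge. By Lemma \ref{edge}(a) the chord is perpendicular to that edge, which contradicts the genericity of $t$.
\end{proof}

We denote the outer unit normal of a facet $F$ by $n_F$.

\begin{lemma}[Creasing Lemma]\label{crease}
Let $P$ be a convex polytope, and for each facet $F$ let $t_F$ be a unit vector parallel to $F$. There are convex polytopes $P_j\to P$ with the following property. Suppose that, along a subsequence, $E_j\in\M(P_j)$ converge to $E\in\M(P)$. Suppose also that $E$ has a contact point on $F$ at which $\langle N,\sigma t_F\rangle>0$, where $\sigma=\pm1$. Then, for large $j$, the region $E_j$ has contact points on two adjacent facets of $P_j$. The normals of these facets converge to $n_F$, and the values of $N$ at these contact points converge to $\sigma t_F$.
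\end{lemma}

\begin{proof}
Write $P=\{x:\langle x,n_F\rangle\leq c_F\text{ for all }F\}$ and $u_F=n_F\times t_F$. Let $\psi_j$ be the convex piecewise linear function that interpolates $s^2$ at the points of $j^{-1}\mathbb Z$. Define
\[
P_j=\big\{x:\ \langle x,n_F\rangle+j^{-1}\psi_j(\langle x,u_F\rangle)\leq c_F\ \text{ for all }F\big\}.
\]
For large $j$ these are convex polytopes, and they converge to $P$. Near any compact subset of the relative interior of $F$, only the inequality indexed by $F$ is active when $j$ is large. There, $\partial P_j$ lies within $O(1/j)$ of $F$ and consists of strips with normals $n_F+O(1/j)$. The strips are separated by edges parallel to $t_F$, at mutual distance $O(1/j)$.

Put $t=\sigma t_F$, and let $p$ be the given contact point. For some small $h>0$, the segment from $p-ht$ to $p+ht$ lies in the relative interior of $F$, its first endpoint is wet for $E$, and its second is dry. For large $j$, some edge of $P_j$ contains in its relative interior a translate of this segment by a vector of length $O(1/j)$. By (C1), the translate begins at a wet point for $E_j$ and ends at a dry point.

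Let $p_j$ be the first point of the translate that is not wet. It is not dry either, since the dry set is open, so $p_j\in\overline{\Sigma_j}$. Lemma \ref{edge} at $p_j$ provides one of the vectors $\pm t$. The points of the edge just before $p_j$ are wet, so by part (a) this vector is $t$. By part (b), both facets through $p_j$ contain contact points with $|N-t|<1/j$.
\end{proof}

\section{Proof of Theorem \ref{generic}}

Let $\mathcal U_\tau$ be the set of $B\in\mathcal K$ such that, for every $E\in\M(B)$ and every $e\in\Sp^2$, the function $\langle N,e\rangle$ is positive somewhere on $\Sigma$. Equivalently, $N(\Sigma)$ lies in no closed hemisphere.

\subsection*{The surfaces are not graphs}
Let $B\in\mathcal U_\tau$ and $E\in\M(B)$. By (F2) the profile is strictly subadditive. Hence each of $E$ and its complement consists of a single component of $\inte B\setminus\Sigma$. Since $\inte B$ is simply connected, every component of $\Sigma$ separates it, so $\Sigma$ is connected.

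Suppose that the projection of $\Sigma$ along some $e\in\Sp^2$ is injective. By invariance of domain it is a homeomorphism onto an open subset of $e^\perp$. It then preserves orientation everywhere or reverses it everywhere, so $\langle N,e\rangle$ does not change sign. This contradicts $B\in\mathcal U_\tau$.

\subsection*{Openness}
Let $B_j\to B$ with $B_j\notin\mathcal U_\tau$. Choose $E_j\in\M(B_j)$ and $e_j\in\Sp^2$ with $\langle N,e_j\rangle\leq0$ on $\Sigma_j$. By (F1) we may assume that $E_j\to E\in\M(B)$ and $e_j\to e$. By (C2), $\langle N,e\rangle\leq0$ on $\Sigma$. Thus $B\notin\mathcal U_\tau$.

\subsection*{Density}
Polytopes are dense in $\mathcal K$. Given a polytope $P$, apply Lemma \ref{crease} with each $t_F$ generic for $F$. We claim that, for large $j$, every element of $\M(P_j)$ has contact points on two non-parallel facets. Otherwise, by (F1), a subsequence of counterexamples $E_j$ converges to some $E\in\M(P)$. By Lemma \ref{contact}, $E$ has a contact point on some facet $F$ with $\langle N,t_F\rangle\neq0$. Lemma \ref{crease} then gives $E_j$ contact points on two adjacent facets, a contradiction.

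It therefore suffices to approximate, by elements of $\mathcal U_\tau$, a polytope $Q$ such that every element of $\M(Q)$ has contact points on two non-parallel facets.

Let $F_1,\dots,F_m$ be the facets of $Q$, with outer normals $n_1,\dots,n_m$. For each $i$, choose $t_i^1$ generic for $F_i$. Let $t_i^2,\dots,t_i^6$ be its successive rotations by $\pi/3$ about $n_i$. These six vectors are the vertices of a regular hexagon centered at the origin in $n_i^\perp$. Two such hexagons in different planes have a convex hull with the origin in its interior. We can thus fix $\delta\in(0,1/4)$ such that $|n_i-n_{i'}|>2\delta$ for $i\neq i'$, and
\begin{equation}\label{hexagons}
\max\big\{\langle t_\iota^h,e\rangle:\ \iota\in\{i,i'\},\ 1\leq h\leq6\big\}>\delta
\end{equation}
whenever $e\in\Sp^2$ and $F_i$, $F_{i'}$ are not parallel.

For $1\leq l\leq6$, say that a region $E\in\M(Q')$ in a polytope $Q'$ has \emph{property $(\mathrm P_l)$} if there are non-parallel facets $F_i,F_{i'}$ of $Q$ and signs $\sigma_i,\sigma_{i'}$ such that, for both $\iota=i$ and $\iota=i'$:
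\begin{itemize}
\item[(i)] for each $h\leq l$, the set $N(\Sigma)$ contains a vector at distance less than $\delta$ from $\sigma_\iota t_\iota^h$;
\item[(ii)] $E$ has a contact point $p$ on a facet $F$ of $Q'$ with
\[
|n_F-n_\iota|<\delta\qquad\text{and}\qquad|N(p)-\sigma_\iota t_\iota^l|<\delta .
\]
\end{itemize}
Condition (ii) implies the case $h=l$ of (i), because $N$ is continuous up to the contact points.

We prove by induction on $l$ that there are polytopes $Q_l$, arbitrarily close to $Q$, such that every element of $\M(Q_l)$ has property $(\mathrm P_l)$.

For $l=1$, apply Lemma \ref{crease} to $Q$ with $t_{F_i}=t_i^1$, obtaining polytopes $P_j\to Q$. Suppose that for infinitely many $j$ some $E_j\in\M(P_j)$ fails $(\mathrm P_1)$. Pass to a limit $E\in\M(Q)$. It has contact points on two non-parallel facets $F_i,F_{i'}$. By Lemma \ref{contact} we can choose them, together with signs $\sigma_\iota$, so that $\langle N,\sigma_\iota t_\iota^1\rangle>0$. By Lemma \ref{crease}, $E_j$ satisfies (ii) for large $j$, a contradiction. So we may take $Q_1=P_j$ for any large $j$.

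Now suppose that $Q_l$ has been constructed, with $l\leq5$. For a facet $F$ of $Q_l$ there is at most one $\iota$ with $|n_F-n_\iota|<\delta$. If there is one, let $t_F$ be the normalized projection of $t_\iota^{l+1}$ to $n_F^\perp$. The angle between $t_\iota^{l+1}$ and $n_F^\perp$ is at most the angle between $n_\iota$ and $n_F$, so
\begin{equation}\label{close}
|t_F-t_\iota^{l+1}|<\delta .
\end{equation}
On the other facets choose $t_F$ arbitrarily. Let $P_j\to Q_l$ be given by Lemma \ref{crease}.

Suppose that for infinitely many $j$ some $E_j\in\M(P_j)$ fails $(\mathrm P_{l+1})$. Pass to a limit $E\in\M(Q_l)$, and take the indices and signs provided by $(\mathrm P_l)$ for $E$. By (C2), condition (i) for $h\leq l$ holds for $E_j$ when $j$ is large. At the contact point $p$ in (ii) for $E$, inequality \eqref{close} gives
\[
\langle N(p),\sigma_\iota t_F\rangle\geq\langle t_\iota^l,t_\iota^{l+1}\rangle-2\delta=\tfrac12-2\delta>0 .
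\]
By Lemma \ref{crease}, the regions $E_j$ have contact points on facets whose normals tend to $n_F$, and at these points $N$ tends to $\sigma_\iota t_F$. By \eqref{close} again, $E_j$ satisfies (ii) with $l+1$ in place of $l$ when $j$ is large. Thus $E_j$ has $(\mathrm P_{l+1})$, a contradiction. We may therefore take $Q_{l+1}=P_j$ for any large $j$, and the induction is complete.

Finally, let $E\in\M(Q_6)$. For either sign $\sigma_\iota$, the vectors $\sigma_\iota t_\iota^1,\dots,\sigma_\iota t_\iota^6$ are all the vertices of the hexagon in $n_\iota^\perp$. By (i) and \eqref{hexagons}, for every $e\in\Sp^2$ the function $\langle N,e\rangle$ is positive somewhere on $\Sigma$. Hence $Q_6\in\mathcal U_\tau$, and $\mathcal U_\tau$ is dense. \qed

\section{Proof of Corollary \ref{cor}}

The space $\mathcal K$ is an open subset of the complete metric space of nonempty compact convex sets, so it is a Baire space. By Theorem \ref{generic}, the set $\bigcap_{m\geq2}\mathcal U_{1/m}$ is a dense $G_\delta$. In a body belonging to it, no isoperimetric surface is a graph. This proves (i).

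Smooth strictly convex bodies are dense in $\mathcal K$ \cite[Section 3.4]{S}. Since $\mathcal U_\tau$ is open and dense, those that lie in $\mathcal U_\tau$ are still dense in $\mathcal K$. This proves (ii). \qed

\end{document}
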